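\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.4cm]{geometry}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calB}{\mathcal{B}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\scrA}{\mathscr{A}}
\newcommand{\scrR}{\mathscr{R}}
\newcommand{\ind}[1]{\mathbf{1}_{#1}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\numberwithin{equation}{section}

\title[The ergodic theorem along quadratic forms]{The ergodic theorem in $L^1$ along quadratic forms}
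\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ergodic averages along a positive definite integral quadratic form in $k$ variables converge almost everywhere, for every integrable function in every dynamical system, if and only if $k\geq 3$. The positive part comes from a weak type $(1,1)$ inequality for discrete Radon transforms along nonsingular forms of degree $d$ in more than $(d-1)2^{d-1}$ variables. We also show that the ergodic theorem weighted by the squares of Hecke eigenvalues fails in $L^1$, which settles a case left open by Kim.
\end{abstract}

\maketitle

\section{Introduction}
Let $(X,\calB,\mathfrak m,T)$ be a dynamical system, by which we mean a probability space with an invertible measure preserving transformation. Given a form $F\in\ZZ[x_1,\dots,x_k]$, consider the averages
\[
\scrA_N f(x)=\frac1{N^k}\sum_{n\in\{1,\dots,N\}^k} f\big(T^{F(n)}x\big).
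\]
They converge almost everywhere whenever $f\in L^p(X)$ and $p>1$. This is due to Bourgain \cite{Bou} in one variable, and to Mirek and Trojan \cite[Theorem A]{MT} in general. At $p=1$, Buczolich and Mauldin \cite{BM} showed that convergence fails along the squares, and LaVictoire \cite{LaV} extended this to higher powers and to the primes. There are positive results in $L^1$ for some non-polynomial sequences, such as $\lfloor n^c\rfloor$ with $c$ close to $1$ \cite{UZ} and random sequences \cite{BCK}. For forms in several variables the endpoint does not seem to have been decided, even for $n_1^2+n_2^2$ or $n_1^2+n_2^2+n_3^2$.

In this article we decide it for all positive definite quadratic forms, and for all other nondegenerate ones apart from the split binary forms.

\begin{mainthm}\label{thm:A}
Let $F$ be a nondegenerate integral quadratic form in $k$ variables. If $k=2$, assume that the discriminant of $F$ is not a square.
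\begin{enumerate}
\item If $k\geq3$, then $\scrA_Nf$ converges almost everywhere for every $f\in L^1(X)$, in every dynamical system.
\item If $k\leq2$, then every non-atomic ergodic system carries a function $f\in L^1(X)$ such that $\sup_N|\scrA_Nf|=\infty$ on a set of positive measure.
\end{enumerate}
\end{mainthm}

The case $k=1$ is the theorem of \cite{BM}. Part (1) follows from an inequality on the integers that holds in every degree. Let $K$ be smooth on $\RR^k\setminus\{0\}$, homogeneous of degree $-k$, and of mean zero on the unit sphere. For finitely supported $f:\ZZ\to\CC$ we put
\[
\calA_Nf(x)=\frac1{N^k}\sum_{n\in\{1,\dots,N\}^k}f\big(x-F(n)\big),\qquad
\calH f(x)=\sum_{n\in\ZZ^k\setminus\{0\}}K(n)f\big(x-F(n)\big).
\]
The $\ell^p$ bounds for $\calH$, $1<p<\infty$, are due to Ionescu and Wainger \cite{IW}. A form is called nonsingular if its gradient has no zero in $\CC^k\setminus\{0\}$.

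\begin{mainthm}\label{thm:B}
Let $F$ be a nonsingular integral form of degree $d\geq2$ in $k>(d-1)2^{d-1}$ variables. There is $C>0$ such that for all finitely supported $f:\ZZ\to\CC$ and all $\lambda>0$,
\[
\Big|\Big\{x\in\ZZ:\sup_{N\in\NN}|\calA_Nf(x)|>\lambda\Big\}\Big|
+\big|\big\{x\in\ZZ:|\calH f(x)|>\lambda\big\}\big|\leq C\lambda^{-1}\|f\|_{\ell^1}.
\]
\end{mainthm}

If $k>(d-1)2^d$, the work of Birch \cite{Bir} bounds the representation numbers pointwise, and the maximal estimate reduces to the Hardy--Littlewood theorem. Theorem \ref{thm:B} needs half as many variables. In this range no such domination is available: for sums of three and four squares the normalized representation numbers are unbounded. By Theorem \ref{thm:A}, the condition on $k$ is optimal for the maximal function when $d=2$.

Part (2) of Theorem \ref{thm:A} is deduced from a criterion for weighted averages (Theorem \ref{thm:neg}). Such averages were studied by Cuny and Weber \cite{CW}, who proved that the divisor function is a good weight in $L^p$ for $p>1$. Buczolich \cite{Buc} reached $p=1$ for the number of prime factors. Kim \cite{Kim} proved that the squares of Hecke eigenvalues are good for $p>1$, and left the case $p=1$ open. We show that the answer is negative.

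\begin{mainthm}\label{thm:C}
Let $w(n)=\lambda_\Phi(n)^2$, where $\lambda_\Phi(n)$ are the normalized eigenvalues of a holomorphic Hecke cusp form $\Phi$ for $\mathrm{SL}_2(\ZZ)$. Then every non-atomic ergodic system carries a function $f\in L^1(X)$ such that
\[
\sup_{N\in\NN}\Big(\sum_{n\leq N}w(n)\Big)^{-1}\Big|\sum_{n\leq N}w(n)f(T^nx)\Big|=\infty
\]
on a set of positive measure. The same holds when $w$ is the indicator function of the sums of two squares.
\end{mainthm}

We do not settle the split binary forms, such as $n_1n_2$, or the closely related case of the divisor function. Their Gauss sums are just too large for Theorem \ref{thm:B}, and their local densities do not satisfy the hypotheses of Theorem \ref{thm:neg}.

Let us describe the proofs. For Theorem \ref{thm:B} we use the circle method only in mean square. This approximates the kernel by a truncated singular series with an error that is summable in $\ell^1$. Each dyadic block of the singular series is then split into a part controlled in $\ell^1$ and a part controlled in $\ell^2$, a strategy that goes back to Fefferman \cite{Fef}. The splitting is a variant of the multi-frequency Calder\'on--Zygmund decomposition of Nazarov, Oberlin and Thiele \cite{NOT}. It costs the $\ell^2$ norm of the Gauss sums in the block, and these norms decay geometrically under our condition on $k$. The $\ell^2$ input is a form of Bourgain's multi-frequency lemma \cite{Bou}, which we prove by the Rademacher--Menshov argument, as in \cite{MT}.

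The mechanism behind the counterexamples is that of \cite{BM} and \cite{LaV}. In particular, we take from those papers the removal of mass from a thickened set of residues, the insertion there of a second copy of the construction, and the random rearrangement. LaVictoire's criterion \cite[Theorem 3.1]{LaV} is stated for increasing sequences, and it offers another route to the sums of two squares. Our criterion allows weights. Its proof replaces their families of pairwise independent functions by a single function whose mean decreases at each step, in the manner of Ornstein \cite{Orn} and Tao \cite{Tao}.

The approximating kernels are constructed in Section \ref{sec:approx}. Section \ref{sec:l2} contains the $\ell^2$ estimates, and Section \ref{sec:weak} the proof of Theorem \ref{thm:B}. The divergence criterion is established in Section \ref{sec:neg}. Theorems \ref{thm:A} and \ref{thm:C} are derived in Section \ref{sec:app}.

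\subsection*{Notation}
We write $e(t)=e^{2\pi it}$ and identify $\TT$ with $[-\frac12,\frac12)$. The Fourier transforms are $\hat f(\xi)=\sum_nf(n)e(-n\xi)$ on $\ZZ$ and $\hat\varphi(\xi)=\int\varphi(y)e(-y\xi)\,dy$ on $\RR$. The letter $M$ denotes the Hardy--Littlewood maximal operator on $\ZZ$. Constants implicit in $\lesssim$ may depend on $F$, on $K$, on the cutoff functions and on $\epsilon$. Functions and sets on $\ZZ/q\ZZ$ are identified with $q$-periodic ones on $\ZZ$.

\section{Approximating kernels}\label{sec:approx}
In Sections \ref{sec:approx}--\ref{sec:weak}, $F$ is as in Theorem \ref{thm:B}, so that
\[
\kappa=\frac{k}{(d-1)2^{d-1}}>1.
\]
Fix a smooth function $\psi$ with compact support in $(-1,1)^k\setminus\{0\}$, and for $j\in\NN$ put
\[
\mu_j=2^{-jk}\sum_{n\in\ZZ^k}\psi(2^{-j}n)\,\delta_{F(n)}.
\]
Since $\nabla F\neq0$ on the support of $\psi$, the push-forward of $\psi(x)\,dx$ under $F$ has a density $\varphi\in C_c^\infty(\RR)$, and $\int\varphi=\int\psi$. Choose $C_0\geq1$ with $\operatorname{supp}\varphi\subset[-C_0,C_0]$. For $n\in\ZZ$ set $\varphi_L(n)=L^{-1}\varphi(n/L)$. By Poisson summation,
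\begin{equation}\label{eq:poisson}
\widehat{\varphi_L}(\xi)=\sum_{n\in\ZZ}\hat\varphi\big(L(\xi+n)\big).
\end{equation}
For a reduced fraction $a/q$ let
\[
G(a/q)=q^{-k}\sum_{r\in(\ZZ/q\ZZ)^k}e\big(-aF(r)/q\big).
\]

We need two estimates of Birch. The first is \cite[Lemma 5.4]{Bir}: for each $\epsilon>0$,
\begin{equation}\label{eq:gauss}
|G(a/q)|\lesssim q^{-\kappa+\epsilon}.
\end{equation}
For the second, write $N=2^j$ and $L=N^d$. Let $\mathfrak M(t)$ be the set of $\xi\in\TT$ such that $|q\xi-a|\leq t/L$ for some coprime $a$, $q$ with $1\leq q\leq t$. Then for $1\leq t\leq N^{d-1}$,
\begin{equation}\label{eq:weyl}
|\widehat{\mu_j}(\xi)|\lesssim N^\epsilon t^{-\kappa},\qquad \xi\notin\mathfrak M(t).
\end{equation}
This is \cite[Lemma 4.3]{Bir} with $t=N^{(d-1)\theta}$. It is stated there for sums over boxes, and the smooth weight is inserted by partial summation. Because of the factor $N^\epsilon$, finitely many values of $\theta$ suffice, so the bound is uniform in $t$. See also \cite{BP} for the weighted version.

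For $s\geq0$ let $\scrR_s$ be the set of reduced fractions $a/q\in[0,1)$ with $2^s\leq q<2^{s+1}$, and put
\[
w_s(n)=\sum_{\theta\in\scrR_s}G(\theta)e(\theta n).
\]

\begin{proposition}\label{prop:approx}
There is $\delta>0$ such that for all $j\in\NN$,
\[
\mu_j=\sum_{s:\,10(s+1)\leq j}\varphi_{2^{jd}}\,w_s+\mathcal E_j,\qquad\text{where}\quad\|\mathcal E_j\|_{\ell^1}\lesssim2^{-\delta j}.
\]
\end{proposition}

\begin{proof}
We may assume that $j\geq10$. Let $Q=2^{\lfloor j/10\rfloor}$. The sum involves exactly the fractions $\theta\in[0,1)$ with denominator less than $Q$, and there are at most $Q^2$ of them. Hence
\[
\widehat{\mathcal E_j}(\xi)=\widehat{\mu_j}(\xi)-\sum_\theta G(\theta)\widehat{\varphi_L}(\xi-\theta).
\]
The arcs of radius $Q/L$ centered at these fractions are disjoint. Their union $\mathfrak N$ contains $\mathfrak M(Q/2)$ and has measure at most $2Q^3/L$.

Splitting $n$ into residue classes modulo $q$ and comparing the resulting Riemann sums with integrals, we get
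\[
\widehat{\mu_j}(a/q+\beta)=G(a/q)\hat\varphi(L\beta)+O\big(q(1+L|\beta|)/N\big).
\]
On $\mathfrak N$ the error is $O(Q^2/N)$. By \eqref{eq:poisson} and the rapid decay of $\hat\varphi$, the function $\widehat{\varphi_L}(\beta)$ differs from $\hat\varphi(L\beta)\ind{|\beta|\leq Q/L}$ by $O(L^{-1/2}Q^{-3})$ in $L^2(\TT)$.

It remains to bound $\widehat{\mu_j}$ off $\mathfrak N$. We have $|\mathfrak M(t)|\lesssim t^2/L$. Dirichlet's theorem gives $\mathfrak M(N^{d/2})=\TT$, and $d/2\leq d-1$. Applying \eqref{eq:weyl} on the sets $\mathfrak M(2t)\setminus\mathfrak M(t)$ for dyadic $t\in[Q/2,N^{d/2}]$, we obtain
\[
\int_{\TT\setminus\mathfrak N}|\widehat{\mu_j}|^2\lesssim N^{2\epsilon}L^{-1}\sum_tt^{2-2\kappa}\lesssim N^{2\epsilon}L^{-1}Q^{2-2\kappa}.
\]
Altogether,
\[
\|\mathcal E_j\|_{\ell^2}\lesssim L^{-1/2}\big(Q^{7/2}N^{-1}+Q^{-1}+N^\epsilon Q^{1-\kappa}\big).
\]
Since $\mathcal E_j$ is supported on $O(L)$ points and $Q$ is comparable to $N^{1/10}$, the Cauchy--Schwarz inequality finishes the proof once $\epsilon$ is small enough.
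\end{proof}

\section{$\ell^2$ theory}\label{sec:l2}
Fix $s\geq0$, and write
\[
Q=2^{s+1},\qquad\calL_s=\big\{2^{jd}:j\geq10(s+1)\big\}.
\]
Every $L\in\calL_s$ satisfies $L\geq Q^{20}$. The set $\scrR_s$ has at most $Q^2$ elements, and their mutual distances modulo $1$ exceed $Q^{-2}$. Given a family $g=(g_\theta:\theta\in\scrR_s)$ in $\ell^2(\ZZ)$, we put
\[
S_Lg(x)=\sum_{\theta\in\scrR_s}e(\theta x)\,(\varphi_L*g_\theta)(x),\qquad\|g\|^2=\sum_{\theta\in\scrR_s}\|g_\theta\|_{\ell^2}^2.
\]

\begin{proposition}\label{prop:l2}
We have
\[
\Big\|\sup_{L\in\calL_s}|S_Lg|\Big\|_{\ell^2}\lesssim(s+1)\|g\|.
\]
If $\int\varphi=0$, then also $\|\sum_{L\in\calL}S_Lg\|_{\ell^2}\lesssim\|g\|$, uniformly over finite sets $\calL\subset\calL_s$.
\end{proposition}

\begin{proof}
By \eqref{eq:poisson}, for $|\xi|\leq\frac12$,
\[
|\widehat{\varphi_L}(\xi)|\lesssim\min\{1,(L|\xi|)^{-1}\},\qquad\Big|\widehat{\varphi_L}(\xi)-\int\varphi\Big|\lesssim L|\xi|+L^{-1}.
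\]
Thus the sequence $(\widehat{\varphi_L}(\xi):L\in\calL_s)$ has bounded total variation, uniformly in $\xi$. If $\int\varphi=0$, it also has uniformly bounded $\ell^1$ norm.

Write $g_\theta=g'_\theta+g''_\theta$, where $\widehat{g'_\theta}$ is the restriction of $\widehat{g_\theta}$ to $|\xi|<Q^{-2}/2$. Then
\[
\sum_{L\in\calL_s}\|S_Lg''\|_{\ell^2}\lesssim\sum_{L\in\calL_s}Q^3L^{-1}\|g\|\lesssim\|g\|,
\]
while the terms of $S_Lg'$ have disjoint Fourier supports. Plancherel's theorem now gives the second assertion. It also shows that for every increasing sequence $(L_i)$ in $\calL_s$,
\begin{equation}\label{eq:orth}
\|S_{L_0}g\|_{\ell^2}^2+\sum_i\|S_{L_{i+1}}g-S_{L_i}g\|_{\ell^2}^2\lesssim\|g\|^2.
\end{equation}

Let $D=Q!$. There are $O(Q^2)$ scales $L\leq QD$ in $\calL_s$. By binary expansion, any numbers $a_0,\dots,a_{2^r}$ satisfy
\[
\max_i|a_i|\leq|a_0|+\sum_{l=0}^r\Big(\sum_{0\leq i<2^{r-l}}|a_{(i+1)2^l}-a_{i2^l}|^2\Big)^{1/2}.
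\]
Together with \eqref{eq:orth}, this bounds the supremum over $L\leq QD$ by $O((s+1)\|g\|)$ in $\ell^2$.

For $L>QD$ and $0\leq u<D$ we have
\[
|\varphi_L*g_\theta(x+u)-\varphi_L*g_\theta(x)|\lesssim Q^{-1}Mg_\theta(x).
\]
Set $h_v=\sum_\theta e(\theta v)g_\theta$, which depends only on $v$ modulo $D$. Then
\[
\sup_{L>QD}|S_Lg(x+u)|\lesssim Mh_{x+u}(x)+Q^{-1}\sum_\theta Mg_\theta(x).
\]
We square this, sum over $x$ and average over $u$. By the Hardy--Littlewood theorem, the Cauchy--Schwarz inequality and the orthogonality of characters modulo $D$,
\[
\Big\|\sup_{L>QD}|S_Lg|\Big\|_{\ell^2}^2\lesssim\frac1D\sum_{v=1}^D\|h_v\|_{\ell^2}^2+\|g\|^2=2\|g\|^2.\qedhere
\]
\end{proof}

\section{Weak type estimates}\label{sec:weak}
We keep the notation of Section \ref{sec:l2}, and set $\sigma_s=\big(\sum_{\theta\in\scrR_s}|G(\theta)|^2\big)^{1/2}$.

\begin{proposition}\label{prop:weak}
For all $s\geq0$, $\lambda>0$ and finitely supported $f$,
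\[
\Big|\Big\{\sup_{L\in\calL_s}|(\varphi_Lw_s)*f|>\lambda\Big\}\Big|\lesssim(s+1)\sigma_s\lambda^{-1}\|f\|_{\ell^1}.
\]
If $\int\varphi=0$, the same bound holds for $\sum_{L\in\calL}(\varphi_Lw_s)*f$, uniformly over finite sets $\calL\subset\calL_s$.
\end{proposition}

\begin{proof}
We may assume that $\sigma_s>0$. Put $\gamma=\lambda/((s+1)\sigma_s)$. Among the dyadic intervals of length at least $Q^{20}$ on which the average of $|f|$ exceeds $\gamma$, let $\calI_1$ consist of the maximal ones. Complete $\calI_1$ to a partition $\calI$ of $\ZZ$ by adding dyadic intervals of length $Q^{20}$. The average of $|f|$ on each $I\in\calI$ is at most $2\gamma$. If $\Omega$ is the union of the $(2C_0+1)$-fold dilates of the intervals in $\calI_1$, then
\begin{equation}\label{eq:omega}
|\Omega|\lesssim\gamma^{-1}\|f\|_{\ell^1}.
\end{equation}

Define $g_\theta$ to be constant on each $I\in\calI$, with value
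\[
G(\theta)\,|I|^{-1}\sum_{y\in I}e(-\theta y)f(y).
\]
Then $\|g\|^2\leq2\sigma_s^2\gamma\|f\|_{\ell^1}$. By Proposition \ref{prop:l2} and Chebyshev's inequality,
\begin{equation}\label{eq:good}
\Big|\Big\{\sup_{L\in\calL_s}|S_Lg|>\lambda/2\Big\}\Big|\lesssim\lambda^{-2}(s+1)^2\sigma_s^2\gamma\|f\|_{\ell^1}=\gamma^{-1}\|f\|_{\ell^1}.
\end{equation}
When $\int\varphi=0$, the same holds for $\sum_{L\in\calL}S_Lg$.

Next, $(\varphi_Lw_s)*f-S_Lg=\sum_{I\in\calI}R_{L,I}$, where
\[
R_{L,I}(x)=\sum_{y\in I}f(y)\,w_s(x-y)\Big(\varphi_L(x-y)-\frac1{|I|}\sum_{y'\in I}\varphi_L(x-y')\Big).
\]
If $L<|I|$, then $I\in\calI_1$ and $R_{L,I}$ is supported in $\Omega$. If $L\geq|I|$, the expression in parentheses is $O(|I|L^{-2})$, and it vanishes unless $|x-y|\leq(C_0+1)L$. Expanding the square and using the separation of $\scrR_s$, we find that
\[
\sum_{|n|\leq(C_0+1)L}|w_s(n)|^2\lesssim L\sigma_s^2+Q^2\Big(\sum_{\theta\in\scrR_s}|G(\theta)|\Big)^2\lesssim(L+Q^4)\sigma_s^2\lesssim L\sigma_s^2.
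\]
So by the Cauchy--Schwarz inequality, $\|R_{L,I}\|_{\ell^1}\lesssim\sigma_s|I|L^{-1}\|f\ind{I}\|_{\ell^1}$ for $L\geq|I|$. Summing over $L$ and $I$ gives
\[
\sum_{x\notin\Omega}\sum_{L\in\calL_s}\big|(\varphi_Lw_s)*f(x)-S_Lg(x)\big|\lesssim\sigma_s\|f\|_{\ell^1}.
\]
Both assertions follow from this bound, \eqref{eq:omega} and \eqref{eq:good}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:B}]
Choose $\psi\geq0$ equal to $1$ on $\{\frac14\leq|x|_\infty\leq\frac12\}$. Then
\[
|\calA_Nf|\leq N^{-k}\sum_{2\leq2^j\leq4N}2^{jk}\mu_j*|f|\lesssim\sup_{j\in\NN}\mu_j*|f|.
\]
By Proposition \ref{prop:approx}, the right-hand side is at most
\[
\sum_{s\geq0}\sup_{L\in\calL_s}\big|(\varphi_Lw_s)*|f|\big|+\sum_{j\in\NN}|\mathcal E_j|*|f|.
\]
The last sum has $\ell^1$ norm $O(\|f\|_{\ell^1})$. Taking $\epsilon=(\kappa-1)/2$ in \eqref{eq:gauss}, we get $\sigma_s\lesssim2^{-\epsilon s}$. We apply Proposition \ref{prop:weak} at the heights $c2^{-\epsilon s/2}\lambda$, with $c$ chosen so that they add up to $\lambda/2$. Since $\sum_s(s+1)2^{-\epsilon s/2}<\infty$, the maximal inequality follows.

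For the singular integral, take a smooth radial function $\chi$ supported in $\{\frac18\leq|x|\leq\frac12\}$ with $\sum_{j\in\ZZ}\chi(2^{-j}x)=1$ for $x\neq0$, and let $\psi=K\chi$. Then $\int\varphi=0$ and $\calH f=\sum_{j\in\NN}\mu_j*f$. The series defining $\calH f(x)$ converges absolutely: Proposition \ref{prop:approx}, applied to a smooth majorant of $|\psi|$, bounds the corresponding kernels pointwise by $O(2^{j/5-jd}+2^{-\delta j})$. Using the second part of Proposition \ref{prop:weak} in the argument above, we obtain the weak type estimate for $\sum_{j\leq J}\mu_j*f$, uniformly in $J$. Finally we let $J\to\infty$.
\end{proof}

\section{Failure of the weak type estimate}\label{sec:neg}
In this section $(\mu_N:N\in\NN)$ is an arbitrary sequence of finitely supported probability measures on $\ZZ$. Let $\calP$ be a set of primes, and let $\calQ$ be the set of square-free products of primes from $\calP$, including $1$. We assume the following.
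\begin{itemize}
\item[(H1)] There are probability measures $\nu_p$ on $\ZZ/p\ZZ$, $p\in\calP$, such that for all $q\in\calQ$ and $r\in\ZZ$,
\[
\lim_{N\to\infty}\mu_N(r+q\ZZ)=\nu_q(r):=\prod_{p\mid q}\nu_p(r).
\]
\item[(H2)] For each $p\in\calP$ there are $a_p,\pi_p\in[0,1]$ and $U_p\subset\ZZ/p\ZZ$ with $|U_p|\geq2$, such that
\[
\nu_p(u)\geq\frac{1-\pi_p}{|U_p|}\quad(u\in U_p),\qquad|U_p\cap(U_p+h)|\leq(1-a_p)|U_p|\quad(h\neq0).
\]
\item[(H3)] For every $\delta>0$, the sum of $a_p$ over the primes $p\in\calP$ with $\pi_p\leq\delta a_p$ diverges.
\end{itemize}

\begin{theorem}\label{thm:neg}
Under \textup{(H1)--(H3)}, the operator $f\mapsto\sup_N|\mu_N*f|$ is not of weak type $(1,1)$ on $\ZZ$. Moreover, every non-atomic ergodic system carries a function $f\in L^1(X)$ such that $\sup_N|\sum_n\mu_N(n)f(T^nx)|=\infty$ on a set of positive measure.
\end{theorem}

We first produce a modulus at which the limit measure is nearly uniform on a set having little overlap with its translates.

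\begin{lemma}\label{lem:mod}
Let $\ell\in\NN$, $0<\zeta<1$ and $q_1\in\calQ$. There are $q\in\calQ$ coprime to $q_1$ and $U\subset\ZZ/q\ZZ$ such that, with $\rho(h)=|U\cap(U+h)|/|U|$,
\begin{itemize}
\item[(a)] $\nu_q(u)\geq(1-\zeta)/|U|$ for $u\in U$;
\item[(b)] $|U|\geq\ell/\zeta$;
\item[(c)] $\rho(i)\leq\zeta/\ell$ for $0<|i|<\ell$;
\item[(d)] $|U|^{-2}\sum_{u,u'\in U}\rho(u-u'+i)\leq\zeta/\ell$ for all $i\in\ZZ$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\Lambda$ be large. By (H3) we can choose $q\in\calQ$ coprime to $q_1$ such that every $p\mid q$ satisfies $p>\ell$ and $\pi_p\leq\zeta a_p/(\Lambda+1)$, and such that $\Lambda\leq\sum_{p\mid q}a_p\leq\Lambda+1$. Let $U$ be the product of the sets $U_p$, $p\mid q$. Then $\sum_{p\mid q}\pi_p\leq\zeta$, which gives (a). Also $|U|\geq2^\Lambda$, and $\rho(i)\leq e^{-\Lambda}$ for $0<|i|<\ell$.

The average in (d) factors over $p\mid q$. At most half of the pairs $u,u'\in U_p$ satisfy $u-u'+i\equiv0\pmod p$, so the factor at $p$ is at most $1-a_p/2$. The average is therefore at most $e^{-\Lambda/2}$. Taking $\Lambda$ large enough gives (b)--(d).
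\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:neg}]
Call a number $m>0$ \emph{admissible} if the following holds. For all $q_0\in\calQ$, $N_0\in\NN$ and $\epsilon>0$, there are $Q\in\calQ$ coprime to $q_0$, a $Q$-periodic function $f\geq0$ of mean at most $m$, and a $Q$-periodic set $E$ of density at least $1-\epsilon$, such that for each $x\in E$ some $N\geq N_0$ satisfies
\begin{equation}\label{eq:adm}
\sum_{n\equiv r\ (\mathrm{mod}\ q_0)}\mu_N(n)f(x-n)\geq\nu_{q_0}(r)\qquad\text{for all }r.
\end{equation}
By periodicity, finitely many values of $N$ suffice. In view of (H1), the constant function $f=2$ shows that $2$ is admissible.

\begin{claim}\label{clm:step}
If $m\in(0,2]$ is admissible, then so is $m-m^3/32$.
\end{claim}

Let us see how the theorem follows. Iterating the claim, we get arbitrarily small admissible numbers $m$. Take $q_0=1$ and $\epsilon=\frac12$, and restrict $f$ to a long interval. This shows that the weak type constant on $\ZZ$ is at least $1/(2m)$, so it is infinite. By Rokhlin's lemma the weak type inequality then fails in every non-atomic ergodic system; this is Conze's principle \cite{Con}. Our averages are positive operators commuting with the ergodic map $T$. By Sawyer's theorem \cite{Saw}, the weak type inequality would hold if the maximal function were finite almost everywhere for all $f\in L^1(X)$. This gives the second assertion.

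It remains to prove Claim \ref{clm:step}. Fix $q_0$, $N_0$ and $\epsilon$. Put $t=m/8\leq\frac14$, and let $0<\eta\leq t/2$ be small in terms of $m$ and $\epsilon$.

\smallskip
\emph{The construction.} Let $Q_1,f_1,E_1$ be given by the admissibility of $m$ for the data $(q_0,N_0,\eta)$. After adding a constant, we may assume that $f_1$ has mean exactly $m$. Choose $D\in\NN$ so that the finitely many measures $\mu_N$ used for $E_1$ are supported in $[-D,D]$. Fix an integer $\ell\geq D/\eta$. Let $q$ and $U$ be given by Lemma \ref{lem:mod} with $\zeta=(\eta/Q_1)^3$ and $q_1=q_0Q_1$.

By (H1) there is $N_0'\geq N_0$ such that
\begin{equation}\label{eq:equi}
\mu_N(r+q_0qQ_1\ZZ)\geq(1-\eta)\nu_{q_0qQ_1}(r)\qquad\text{for all }r\text{ and all }N\geq N_0'.
\end{equation}
Let $Q_2,f_2,E_2$ be given by the admissibility of $m$ for the data $(q_0qQ_1,N_0',\eta)$.

We now make two independent random choices. First, let $\Gamma\subset\ZZ/q\ZZ$ contain each residue independently with probability $\alpha=t/(\ell|U|)$. Put
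\[
W=U+\{1,\dots,\ell\},\qquad B=\Gamma+W,\qquad g(y)=|U|\sum_{i=1}^\ell\ind{\Gamma}(y-i).
\]
Then $\EE g(y)=t$, and
\begin{equation}\label{eq:comb}
\sum_{u\in U}g(x-u)\geq|U|\qquad\text{for }x\in B.
\end{equation}
By (c), we have $(1-\zeta)\ell|U|\leq|W|\leq\ell|U|$. So the probability $\beta=1-(1-\alpha)^{|W|}$ that a given point lies in $B$ satisfies
\begin{equation}\label{eq:beta}
t-t^2\leq(1-\eta)t-t^2/2\leq\beta\leq t.
\end{equation}
Second, divide $\ZZ/q\ZZ$ into \emph{cells}, which are consecutive intervals of length $\ell$, the last one possibly shorter. Let $\tau:\ZZ/q\ZZ\to\ZZ/Q_1\ZZ$ be constant on each cell, with independent uniformly distributed values. We define
\[
b(y)=\ind{y\notin B}\,f_1\big(y+\tau(y)\big),\qquad f=b+(1-m/2)\,g\,f_2.
\]
The function $f$ is nonnegative and has period $Q=qQ_1Q_2\in\calQ$, which is coprime to $q_0$. By the Chinese remainder theorem and \eqref{eq:beta}, its expected mean is at most
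\begin{equation}\label{eq:mean}
(1-t+t^2)m+(1-m/2)tm=m-\tfrac3{64}m^3.
\end{equation}

\smallskip
\emph{Regular points.} For $c\in\ZZ/Q_1\ZZ$ let
\[
Y_c(x)=\frac1{|U|}\sum_{u\in U}\ind{x-u\notin B}\,\ind{\tau(x-u)=c}.
\]
Its expectation is $(1-\beta)/Q_1$. We estimate its variance. The pairs $(u,u')$ for which $x-u$ and $x-u'$ lie in the same cell make up a proportion at most $\ell/|U|\leq\zeta$ of all pairs. For any other pair put $v=|W\cap(W+u-u')|$. The covariance of the two corresponding terms equals
\[
Q_1^{-2}\big((1-\alpha)^{2|W|-v}-(1-\alpha)^{2|W|}\big)\leq\alpha v\leq\alpha|U|\sum_{i,i'=1}^\ell\rho(u-u'+i-i').
\]
By (d), the average of the right-hand side over $u,u'\in U$ is at most $t\zeta$. Thus $Y_c(x)$ has variance at most $2\zeta$.

Call $x$ \emph{regular} if $Y_c(x)\geq(\frac34-\eta)/Q_1$ for every $c$. Since $\beta\leq\frac14$, Chebyshev's inequality shows that a given $x$ fails to be regular with probability at most $2\zeta Q_1^3/\eta^2=2\eta$.

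\smallskip
\emph{Short averages.} Let $E'$ be the set of $x$ such that $x+\tau(x)\in E_1$ and the interval $[x-D,x+D]$, taken modulo $q$, lies in one cell and misses $B$. For $x\in E'$ and $|n|\leq D$,
\[
f(x-n)\geq f_1\big(x+\tau(x)-n\big).
\]
Hence \eqref{eq:adm} holds at $x$, with the value of $N$ that works for $f_1$ at $x+\tau(x)$.

\smallskip
\emph{Long averages.} Let $E''$ be the set of regular points in $B\cap E_2$. Take $x\in E''$, and let $N\geq N_0'$ be the value that works for $f_2$ at $x$. Fix $r$, and split the class $n\equiv r\pmod{q_0}$ into classes modulo $q_0qQ_1$. On each of them $g(x-n)$ and $b(x-n)$ are constant. Using the defining property of $f_2$, then (a) and \eqref{eq:comb}, we get
\[
\sum_{n\equiv r\ (\mathrm{mod}\ q_0)}\mu_N(n)g(x-n)f_2(x-n)\geq\nu_{q_0}(r)\sum_{u\in U}\nu_q(u)g(x-u)\geq(1-\eta)\nu_{q_0}(r).
\]
Using \eqref{eq:equi}, (a) and the regularity of $x$, we also get
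\begin{align*}
\sum_{n\equiv r\ (\mathrm{mod}\ q_0)}\mu_N(n)b(x-n)
&\geq(1-\eta)^2\nu_{q_0}(r)\sum_{z\in\ZZ/Q_1\ZZ}\nu_{Q_1}(z)\sum_{c\in\ZZ/Q_1\ZZ}Y_c(x)f_1(x-z+c)\\
&\geq(1-\eta)^2\big(\tfrac34-\eta\big)\,m\,\nu_{q_0}(r).
\end{align*}
As $\eta\to0$, the quantity
\[
(1-\eta)(1-m/2)+(1-\eta)^2\big(\tfrac34-\eta\big)m
\]
tends to $1+m/4$. So \eqref{eq:adm} holds at $x$ if $\eta$ is small.

\smallskip
\emph{The exceptional set.} Let $E=E'\cup E''$. A point $x\notin E$ falls into one of the following cases.
\begin{itemize}
\item The interval $[x-D,x+D]$ does not lie in one cell. There are at most $2q/\ell$ cells, so these points have density at most $4D/\ell\leq4\eta$.
\item We have $x\notin B$, but $[x-D,x+D]$ meets $B$. Then $x\in\Gamma+U+i$ for some $i\in[1-D,0]\cup[\ell+1,\ell+D]$. This has probability at most $2D|U|\alpha\leq2\eta$.
\item We have $x+\tau(x)\notin E_1$ or $x\notin E_2$. These points have density at most $2\eta$.
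\item The point $x$ is not regular. This has probability at most $2\eta$.
\end{itemize}
The expected density of $\ZZ\setminus E$ is therefore at most $10\eta$. By \eqref{eq:mean}, some choice of $\Gamma$ and $\tau$ satisfies
\[
\operatorname{mean}(f)+\eta^{-1/2}\operatorname{dens}(\ZZ\setminus E)\leq m-\tfrac3{64}m^3+10\sqrt\eta.
\]
For small $\eta$ the right-hand side is at most $m-m^3/32$. Then $f$ has mean at most $m-m^3/32$, and $\ZZ\setminus E$ has density at most $2\sqrt\eta\leq\epsilon$. This proves the claim, and with it the theorem.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Quadratic forms}
\begin{proof}[Proof of Theorem \ref{thm:A}]
Let $k\geq3$. A nondegenerate quadratic form is nonsingular, so Theorem \ref{thm:B} applies. By Calder\'on's transference principle \cite{Cal}, the operator $f\mapsto\sup_N|\scrA_Nf|$ is of weak type $(1,1)$ in every dynamical system. Hence the functions $f$ for which $\scrA_Nf$ converges almost everywhere form a closed subset of $L^1(X)$. This subset contains $L^2(X)$ by \cite[Theorem A]{MT}, which proves (1). The same argument applies to every form in Theorem \ref{thm:B}.

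For (2), let $\mu_N$ be the distribution of $F(n)$ for $n$ uniform in $\{1,\dots,N\}^k$. By the Chinese remainder theorem, (H1) holds for any set of primes, with $\nu_p$ the distribution of $F$ on $(\ZZ/p\ZZ)^k$.

Suppose that $k=2$ and that $F$ has discriminant $\Delta$. Let $\calP$ consist of the odd primes modulo which $\Delta$ is a quadratic non-residue. Since $\Delta$ is not a square, $\sum_{p\in\calP}1/p=\infty$ by Dirichlet's theorem. For $p\in\calP$, the reduction of $F$ is equivalent to the norm form of $\mathbb F_{p^2}$ over $\mathbb F_p$, so it takes each nonzero value exactly $p+1$ times. Thus (H2) holds with
\[
U_p=(\ZZ/p\ZZ)^\times,\qquad a_p=\frac1{p-1},\qquad\pi_p=\frac1{p^2},
\]
and (H3) follows.

Suppose that $F(n)=an^2$. Let $\calP$ consist of the primes $p\geq5$ not dividing $a$, and let $U_p$ be the set of nonzero values of $F$ modulo $p$. For $h\neq0$ the equation $ax^2-ay^2=h$ has $p-1$ solutions modulo $p$, and each element of $U_p\cap(U_p+h)$ accounts for four of them. So (H2) and (H3) hold with $a_p=\frac12$ and $\pi_p=1/p$.

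In both cases Theorem \ref{thm:neg} completes the proof.
\end{proof}

\subsection{Multiplicative weights}
\begin{proposition}\label{prop:mult}
Let $w\geq0$ be multiplicative, with $w(p^j)\leq(j+1)^2$ for all prime powers. Suppose that there is $z\in(0,1]$ such that for each odd square-free $q$, some $c_q>0$ satisfies
\begin{equation}\label{eq:ap}
\sum_{\substack{n\leq x\\ n\equiv a\ (\mathrm{mod}\ q)}}w(n)\sim c_q\,x(\log x)^{z-1}\qquad\text{for all }a\text{ coprime to }q.
\end{equation}
Suppose also that $\sum_{p:\,w(p)\leq\delta}1/p=\infty$ for every $\delta>0$. Then the probability measures $\mu_N$ proportional to $w\ind{[1,N]}$ satisfy \textup{(H1)--(H3)}.
\end{proposition}

\begin{proof}
Let $\calP$ be the set of odd primes, and put $s_p=\sum_{j\geq1}w(p^j)p^{-j}$. Fix $q\in\calQ$ and $r\in\ZZ$, and let $q'=\gcd(r,q)$. Each $n\equiv r\pmod q$ factors uniquely as $n_1n_2$, where $n_1$ has the same prime divisors as $q'$ and $n_2$ is coprime to $q$. For a given $n_1$, the number $n_2$ ranges over $\prod_{p\mid q'}(p-1)$ reduced classes modulo $q$.

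We apply \eqref{eq:ap} with $x=N/n_1$. After division by $N(\log N)^{z-1}$, the contribution of $n_1$ is $O_q\big(w(n_1)n_1^{-1}(1+\log n_1)\big)$, which is summable over $n_1$. By dominated convergence,
\[
\lim_{N\to\infty}\frac1{N(\log N)^{z-1}}\sum_{\substack{n\leq N\\ n\equiv r\ (\mathrm{mod}\ q)}}w(n)=c_q\prod_{p\mid q'}(p-1)s_p.
\]
After normalization this is (H1), where $\nu_p$ has mass $\pi_p=s_p/(1+s_p)$ at $0$ and is constant on $U_p=(\ZZ/p\ZZ)^\times$. Hence (H2) holds with $a_p=1/(p-1)$. Since $\pi_p\leq w(p)/p+O(p^{-2})$, so does (H3).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
By Theorem \ref{thm:neg}, it is enough to check the hypotheses of Proposition \ref{prop:mult}.

Let $w=\lambda_\Phi^2$. This function is multiplicative, and $w(p^j)\leq(j+1)^2$ by Deligne's bound \cite{Del}. For a Dirichlet character $\chi$ modulo $q$, we have
\[
\sum_{n\geq1}\frac{\lambda_\Phi(n)^2\chi(n)}{n^s}=\frac{L(s,\chi)\,L(s,\operatorname{Sym}^2\Phi\otimes\chi)}{L(2s,\chi^2)},
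\]
where the Euler factors at $p\mid q$ are omitted. Since $\Phi$ has level one, $L(s,\operatorname{Sym}^2\Phi\otimes\chi)$ is entire \cite{Shi,GJ}. So the series extends holomorphically to $\Re s\geq1$, except that for principal $\chi$ it has a simple pole at $s=1$ with positive residue \cite{Ran}. The orthogonality of characters and the Wiener--Ikehara theorem now give \eqref{eq:ap} with $z=1$. By the Sato--Tate theorem \cite{BGHT}, the primes with $\lambda_\Phi(p)^2\leq\delta$ have positive density for every $\delta>0$.

The indicator function of the sums of two squares is multiplicative and vanishes at every prime $p\equiv3\pmod4$. For this function, \eqref{eq:ap} with $z=\frac12$ is a theorem of Prachar \cite{Pra}.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BGHT} T. Barnet-Lamb, D. Geraghty, M. Harris and R. Taylor, \emph{A family of Calabi--Yau varieties and potential automorphy II}, Publ. Res. Inst. Math. Sci. \textbf{47} (2011), 29--98.
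\bibitem{Bir} B. J. Birch, \emph{Forms in many variables}, Proc. Roy. Soc. London Ser. A \textbf{265} (1962), 245--263.
\bibitem{Bou} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES \textbf{69} (1989), 5--45.
\bibitem{BP} T. D. Browning and S. M. Prendiville, \emph{Improvements in Birch's theorem on forms in many variables}, J. Reine Angew. Math. \textbf{731} (2017), 203--234.
\bibitem{Buc} Z. Buczolich, \emph{Ergodic averages with prime divisor weights in $L^1$}, arXiv:1610.00511.
\bibitem{BM} Z. Buczolich and R. D. Mauldin, \emph{Divergent square averages}, Ann. of Math. (2) \textbf{171} (2010), 1479--1530.
\bibitem{BCK} W. Burstein, L. Catani and B. Krause, \emph{Pointwise convergence of random ergodic averages at the $L^1$ endpoint}, arXiv:2610.04106.
\bibitem{Cal} A. P. Calder\'on, \emph{Ergodic theory and translation-invariant operators}, Proc. Nat. Acad. Sci. U.S.A. \textbf{59} (1968), 349--353.
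\bibitem{Con} J.-P. Conze, \emph{Convergence des moyennes ergodiques pour des sous-suites}, Bull. Soc. Math. France, M\'em. \textbf{35} (1973), 7--15.
\bibitem{CW} C. Cuny and M. Weber, \emph{Ergodic theorems with arithmetical weights}, Israel J. Math. \textbf{217} (2017), 139--180.
\bibitem{Del} P. Deligne, \emph{La conjecture de Weil. I}, Publ. Math. IH\'ES \textbf{43} (1974), 273--307.
\bibitem{Fef} C. Fefferman, \emph{Inequalities for strongly singular convolution operators}, Acta Math. \textbf{124} (1970), 9--36.
\bibitem{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic representations of $\mathrm{GL}(2)$ and $\mathrm{GL}(3)$}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{11} (1978), 471--542.
\bibitem{IW} A. D. Ionescu and S. Wainger, \emph{$L^p$ boundedness of discrete singular Radon transforms}, J. Amer. Math. Soc. \textbf{19} (2006), 357--383.
\bibitem{Kim} J. Kim, \emph{Ergodic averages with the Hecke eigenvalue square weights and the Piltz divisor function weights}, arXiv:2211.11552.
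\bibitem{LaV} P. LaVictoire, \emph{Universally $L^1$-bad arithmetic sequences}, J. Anal. Math. \textbf{113} (2011), 241--263.
\bibitem{MT} M. Mirek and B. Trojan, \emph{Discrete maximal functions in higher dimensions and applications to ergodic theory}, Amer. J. Math. \textbf{138} (2016), 1495--1532.
\bibitem{NOT} F. Nazarov, R. Oberlin and C. Thiele, \emph{A Calder\'on--Zygmund decomposition for multiple frequencies and an application to an extension of a lemma of Bourgain}, Math. Res. Lett. \textbf{17} (2010), 529--545.
\bibitem{Orn} D. Ornstein, \emph{On the pointwise behavior of iterates of a self-adjoint operator}, J. Math. Mech. \textbf{18} (1968/69), 473--477.
\bibitem{Pra} K. Prachar, \emph{\"Uber Zahlen der Form $a^2+b^2$ in einer arithmetischen Progression}, Math. Nachr. \textbf{10} (1953), 51--54.
\bibitem{Ran} R. A. Rankin, \emph{Contributions to the theory of Ramanujan's function $\tau(n)$ and similar arithmetical functions. II}, Proc. Cambridge Philos. Soc. \textbf{35} (1939), 357--372.
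\bibitem{Saw} S. Sawyer, \emph{Maximal inequalities of weak type}, Ann. of Math. (2) \textbf{84} (1966), 157--174.
\bibitem{Shi} G. Shimura, \emph{On the holomorphy of certain Dirichlet series}, Proc. London Math. Soc. (3) \textbf{31} (1975), 79--98.
\bibitem{Tao} T. Tao, \emph{Failure of the $L^1$ pointwise and maximal ergodic theorems for the free group}, Forum Math. Sigma \textbf{3} (2015), e27.
\bibitem{UZ} R. Urban and J. Zienkiewicz, \emph{Weak type $(1,1)$ estimates for a class of discrete rough maximal functions}, Math. Res. Lett. \textbf{14} (2007), 227--237.
\end{thebibliography}

\end{document}
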